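\documentclass[leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Y{\mathbb Y}
\def\T{\mathbb T}
\def\H{{\cal H}}
\def\M{\mathbf M}
\def\a{\alpha}
\def\e{\epsilon}
\def\vt{\vartheta}
\def\pa{\partial}
\def\bs{\setminus}
\def\wg{\wedge}
\def\car{\operatorname{car}}
\def\spt{\operatorname{spt}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\qed{\hfill$\Box$\bigskip}
\def\nd{\noindent\textbf{Proof. }}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\begin{document}

\begin{center}{\Large\textbf{Explicit and sharp angle conditions for the minimality of unions of minimal cones}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
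\end{center}

\vskip 1cm

\centerline{\large\textbf{Abstract.}}

We give explicit angles beyond which a union of minimal cones is minimal, without any uniqueness or stability assumption. In dimension 2 this holds for all cones that minimize with coefficients in a given finite field, including planes, $\Y$, $\T$ and $\Y\times\Y$. For two 2-planes the angle $\arccos(\sqrt2-1)\approx65.53^\circ$ is enough. In dimension $d\ge3$ it holds for all Almgren minimal cones. For $d\ge8$ and cones that minimize modulo 2 we find the optimal angle, which is $2\pi/(3d)$. In these dimensions this proves Morgan's conjecture for pairs of planes with equal characteristic angles.

\bigskip

\textbf{AMS classification.} 28A75, 49Q15, 49Q20

\bigskip

\textbf{Key words.} Plateau's problem, Minimal cones, Unions of cones, Morgan's conjecture, Flat chains, Retractions

\tableofcontents

\section{Introduction}

The subject of this article is the following question: how far apart must several minimal cones be for their union to be minimal?

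A closed set is minimal in the sense of Almgren \cite{Al76} if no compactly supported Lipschitz deformation decreases its Hausdorff measure. Blow-up limits of such sets are minimal cones \cite{DJT}, so these cones are the models for the singularities of soap films. The 2-dimensional ones in $\R^3$ are the plane, the cone $\Y$ formed by three half planes at $120^\circ$, and the tetrahedral cone $\T$ \cite{Ta}. In higher codimension there is no classification. The known 2-dimensional examples are these three, the product $\Y\times\Y$ of two tripods \cite{YXY}, and unions.

Morgan \cite{Mo93} conjectured that two $d$-planes form a minimal set exactly when the sum of their characteristic angles is at least $2\pi/3$. Lawlor \cite{La94} proved that this condition is necessary. In the other direction, Liang showed that almost orthogonal planes have a minimal union \cite{2p,2ptopo}. She then proved \cite[Theorem 1.1]{Li18} that the same holds for two 2-dimensional minimal cones, provided both are \emph{Almgren unique} and \emph{sliding stable}, and she left open whether these assumptions are needed. They were verified for the four cones above in \cite{stablePYT,uniquePYT,stableYXY}. The proofs in \cite{2p,2ptopo,Li18} go by compactness and give no value for the angle.

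We write $\a_{K^1,K^2}$ for the smallest angle between the linear spans of two cones. We call a cone \emph{$\F_q$-minimal} if it carries a size minimizing chain with coefficients in the field with $q$ elements (Definition \ref{Fq}). For $q=2$ this is area minimality modulo 2. Here are the results.

\begin{thm}[unions of 2-dimensional cones]\label{two}
Let $K^1,\dots,K^m\subset\R^n$ be 2-dimensional $\F_q$-minimal cones, $m\ge2$. If
\[\cos\a_{K^i,K^j}\le\frac1{(2q+1)(m-1)}\quad\mbox{for all }i\ne j,\]
then their union is $\F_{q^m}$-minimal, and in particular Almgren minimal. For $m=2$ the condition $\cos\a_{K^1,K^2}\le 1/(2q-1)$ is enough.
\end{thm}

\begin{thm}[two 2-planes]\label{planes}
If two 2-planes satisfy $\cos\a_{P^1,P^2}\le\sqrt2-1$, then $P^1\cup P^2$ is Almgren minimal.
\end{thm}

\begin{thm}[arbitrary minimal cones of dimension at least 3]\label{high}
Let $d\ge3$, and let $K^1,\dots,K^m\subset\R^n$ be $d$-dimensional Almgren minimal cones. If
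\[\a_{K^i,K^j}\ge\theta_d:=2\arctan\frac{\pi}{2\sqrt{d(d-2)}}\quad\mbox{for all }i\ne j,\]
then their union is Almgren minimal.
\end{thm}

\begin{thm}[the optimal angle]\label{sharp}\

$1^\circ$ Let $d\ge8$, and let $K^1,K^2\subset\R^n$ be $d$-dimensional $\F_2$-minimal cones with $\a_{K^1,K^2}\ge 2\pi/(3d)$. Then $K^1\cup K^2$ is $\F_4$-minimal, and in particular Almgren minimal.

$2^\circ$ Let $d\ge2$ and $0<\a<2\pi/(3d)$. Every $d$-dimensional minimal cone has two copies, at angle $\a$, whose union is not Almgren minimal.
\end{thm}

\begin{cor}\label{morgan}
For $d\ge8$, two $d$-planes whose characteristic angles are all equal to $\a>0$ form an Almgren minimal set if and only if $d\a\ge2\pi/3$.
\end{cor}

\begin{rem}
$1^\circ$ Every 2-dimensional $\Z_p$-topologically minimal cone, $p$ prime, is $\F_q$-minimal for an explicit power $q$ of $p$ (Proposition \ref{top}). So any two such cones have an Almgren minimal almost orthogonal union, with no further assumption. For any two of the cones plane, $\Y$, $\T$, $\Y\times\Y$, it suffices that $\cos\a\le1/31$.

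$2^\circ$ The angle $\theta_d$ depends neither on the cones, nor on $m$, nor on $n$. We have $\theta_3\approx84.4^\circ$ and $\theta_d\sim\pi/d$. By Theorem \ref{sharp} $2^\circ$, it is optimal up to a factor which tends to $3/2$.

$3^\circ$ For two 2-planes, the threshold in terms of the smallest angle now lies between $60^\circ$ and $65.54^\circ$.
\end{rem}

The proofs use neither existence of minimizers nor compactness. We project a competitor in several ways onto the spans of the cones, and bound a weighted sum of Jacobians at each point. Sums of projections go back to Morgan \cite{Mo84}. There are three further ingredients.

$1^\circ$ \emph{Cancellation on the overlap.} A competitor gains area where the parts spanning the different cones overlap. A linear combination of these parts vanishes on some of the overlap. It still spans $K^1$ after a projection which collapses the other cones, and this extra inequality pays for the overlap. Combinations of chains modulo 2 were used for products of cones in \cite{YXY} and by Huang, Liang and Zhang \cite{HLZ}.

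$2^\circ$ \emph{Retractions that vanish outside a wedge.} These are due to Lawlor \cite{La91}. Theorem \ref{high} is a short application of his retraction onto a plane. The point is that it also works for a subspace of dimension larger than $d$, and so needs no information on the cone inside.

$3^\circ$ \emph{A Steiner problem.} After a complexification, and in the variable $w=\gamma^d$, $\gamma\in\C$, the two cones become two rays at $120^\circ$. We lift the paired calibration \cite{LM94,Br91} of the planar tripod to four nonlinear retractions. The competitor in Theorem \ref{sharp} $2^\circ$ is Lawlor's \cite{La94}, written for cones.

\medskip

One case is left open. In dimension 2 we do not treat a cone that is only assumed to be Almgren minimal. Theorem \ref{two} covers the four cones to which the theorem of \cite{Li18} was applied, but we do not claim that the assumptions of \cite{Li18} imply $\F_q$-minimality. We know of no 2-dimensional minimal cone that fails to be $\F_q$-minimal for all $q$.

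Section 2 contains the definitions and a comparison lemma. Sections 3 to 6 prove the four theorems in the order stated, and Section 7 lists the remaining questions.

\section{Definitions and preliminaries}

\subsection{Some useful notation}

$B$ is the open unit ball and $\H^d$ is the Hausdorff measure. Cones are closed, centered at $0$, and equal to the support of the restriction of $\H^d$ to them.

If $P^1,P^2$ are the spans of $K^1,K^2$, then $\cos\a_{K^1,K^2}$ is the maximum of $\langle x,y\rangle$ over unit vectors $x\in P^1$, $y\in P^2$. Testing only vectors of the cones changes this maximum by at most a factor depending on the shapes of the cones, so it gives the same notion of almost orthogonality.

For a $C^1$ map $f$ and a $d$-plane with unit simple $d$-vector $\xi$, the Jacobian is $Jf=Jf(\xi)=|\wg_dDf(\xi)|$. In $\int_FJf$ the measure is $\H^d$ and $\xi$ is the approximate tangent plane of $F$.

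\subsection{Minimal cones and minimizing chains}

\begin{defn}
A cone $K$ with $\H^d(K\cap B)<\infty$ is (Almgren) minimal if
\[\H^d(\varphi(K\cap B))\ge\H^d(K\cap B)\]
for every Lipschitz map $\varphi$ with $\varphi(B)\subset B$ which is the identity outside a compact subset of $B$.
\end{defn}

By scaling, this is the usual definition. It does not depend on the ambient space \cite[Remark 2.10]{Li18}. Minimal cones are rectifiable \cite{Al76,DS00}.

Let $G$ be a finite abelian group, in which all nonzero elements have norm 1. By a \emph{$G$-chain} we mean a compactly supported rectifiable flat $d$-chain of finite mass with coefficients in $G$ \cite{Fl66,Wh99}. Such a chain $R$ is given by a $G$-valued coefficient function on an oriented rectifiable set. Its carrier $\car R$ is the set where the coefficient is nonzero, and its mass is $\M(R)=\H^d(\car R)$.

Lipschitz maps and group homomorphisms act on chains and commute with $\pa$. The image of a chain under $f$ depends only on the restriction of $f$ to its support, and $\M(f_\sharp R)\le\H^d(f(\car R))$. A $G^m$-chain is an $m$-tuple of $G$-chains, and its carrier is the union of their carriers.

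A chain $T$ is \emph{minimizing} if $\M(T)\le\M(R)$ whenever $\pa R=\pa T$. By orthogonal projection, it is enough to test chains $R$ in a subspace containing $T$.

\begin{defn}\label{Fq}
A cone $K$ is $\F_q$-minimal if there is a minimizing $\F_q$-chain $T$ with $\car T=K\cap B$, up to a null set, and $\spt\pa T\subset\pa B$.
\end{defn}

Such a cone is Almgren minimal, as one sees by taking $R=\varphi_\sharp T$. Only the additive group of $\F_q$ enters the definition. If $q'\ge q$ is a power of the same prime, this group is a direct summand of $\F_{q'}$, so $K$ is also $\F_{q'}$-minimal. Planes are $\F_2$-minimal.

\subsection{Comparison through a retraction}

Let $V$ be a Euclidean space. We call $\Phi:\R^n\to V$ \emph{admissible} if it is continuous, smooth on $\{\Phi\ne0\}$, and has bounded Jacobian there. We put $J\Phi=0$ on $\{\Phi=0\}$. Linear maps are admissible.

An admissible map need not be Lipschitz, so we truncate it. For $0<\delta<1/2$ set $\Theta_\delta(x)=\min\{1,(2-2\delta/|x|)_+\}\,x$. This map is 2-Lipschitz, vanishes for $|x|\le\delta$, and is the identity for $|x|\ge2\delta$. Hence $\Theta_\delta\circ\Phi$ is locally Lipschitz. If $F$ is rectifiable with finite measure, the area formula gives
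\be\label{area}\limsup_{\delta\to0}\H^d(\Theta_\delta\circ\Phi(F))\le\int_FJ\Phi,\ee
because the error is at most $2^d\sup J\Phi\cdot\H^d(F\cap\{0<|\Phi|<2\delta\})$.

\begin{lem}\label{comp}
Let $T$ be a minimizing chain in a subspace $P$, with $\spt\pa T\subset\pa B$, and let $T'$ be a chain, possibly zero. Let $\Phi$ be admissible, equal to a linear isometry on $P$, and zero on $\spt T'$. Then
\[\M(T)\le\int_{\car R}J\Phi\quad\mbox{whenever }\pa R=\pa T+\pa T'.\]
\end{lem}

\nd The map $\Theta_\delta\circ\Phi$ sends $T'$ to $0$, and agrees with the isometry $\Phi|_P$ on $\spt\pa T$. So $(\Theta_\delta\circ\Phi)_\sharp R$ has the same boundary as the minimizing chain $(\Phi|_P)_\sharp T$. Now apply (\ref{area}).\qed

\subsection{Topologically minimal cones}

We recall the definition from \cite{topo,Li18}. A closed set $F$ is a $\Z_p$-topological competitor of a 2-dimensional cone $K\subset\R^n$ if two conditions hold for some ball $B'$. First, $F\bs B'=K\bs B'$. Second, every Euclidean $(n-3)$-sphere outside $B'\cup K$ that is nonzero in $H_{n-3}(\R^n\bs K;\Z_p)$ is nonzero in $H_{n-3}(\R^n\bs F;\Z_p)$.

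The cone is $\Z_p$-topologically minimal if $\H^2(K\bs F)\le\H^2(F\bs K)$ for all such $F$. It is then Almgren minimal \cite{topo}, so $K\cap\pa B$ is a finite graph made of arcs of great circles \cite[Proposition 14.1]{DJT}.

\begin{pro}\label{top}
Let $p$ be prime, let $K$ be a 2-dimensional $\Z_p$-topologically minimal cone, and let $b$ be the first Betti number of $K\cap\pa B$. Then $K$ is $\F_{p^b}$-minimal.
\end{pro}

\nd Let $D=[-1,1]^n$, and let $\gamma_1,\dots,\gamma_b$ be a basis of the $\Z_p$-cycles of the polygonal graph $K\cap\pa D$. The cones $0*\gamma_i$ form a polyhedral $\Z_p^b$-chain $T$, carried by a subset of $K\cap D$. We claim that
\be\label{claim}\M(R)\ge\H^2(K\cap D)\quad\mbox{whenever }\pa R=\pa T.\ee
This shows that $T$ is minimizing and is carried by almost all of $K\cap D$. The restriction of a minimizing chain to a Borel set is minimizing, so the restriction of $T$ to $B$ is the required chain.

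We may assume that $R$ is polyhedral and lies in $D$. Indeed, take polyhedral $R_k\to R$ in the flat norm with $\M(R_k)\to\M(R)$. Then $\pa T-\pa R_k=A_k+\pa C_k$, with polyhedral chains $A_k,C_k$ whose masses tend to $0$. Push everything into $D$ by the nearest point projection, which is 1-Lipschitz and piecewise affine, and replace $R$ by $R_k+C_k+0*A_k$.

Now let $F$ be the union of $\spt R$ and the closure of $K\bs D$, and let $B'$ be a ball containing $D$. Suppose a sphere outside $B'\cup K$ is nonzero in the homology of $\R^n\bs K$. By Alexander duality it links the infinite cone over some $\gamma_i$. Replacing $0*\gamma_i$ by the $i$-th component of $R$ changes this cycle by a boundary in $D$, and so does not change the linking number. The new cycle lies in $F$. Hence $F$ is a topological competitor, and (\ref{claim}) follows.\qed

The plane, $\Y$ and $\T$ are $\Z_2$-topologically minimal \cite{LM94}, and so is $\Y\times\Y$ \cite{YXY}. Their Betti numbers $b$ are $1,2,3,4$. Hence all four cones are $\F_{16}$-minimal.

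\section{Unions of 2-dimensional cones}

In this section we prove Theorem \ref{two}. Set $\kappa=1/q$ for the general statement, and $\kappa=1/(q-1)$ for the statement with $m=2$. Put $\e=\kappa/(2+\kappa)$. In both cases
\be\label{eps}(m-1)\cos\a_{K^i,K^j}\le\e\quad(i\ne j),\qquad 2\e=\kappa(1-\e).\ee

\subsection{Two families of projections}

Let $P^j$ be the span of $K^j$. For $z=\sum z_j$ with $z_j\in P^j$, put $\|z\|^2=\sum|z_j|^2$. By (\ref{eps}),
\be\label{gram}\big||z|^2-\|z\|^2\big|\le\frac\e{m-1}\sum_{i\ne j}|z_i||z_j|\le\e\|z\|^2.\ee
So the sum $P=\sum P^j$ is direct, and $\pi_jz=z_j$ defines a projection $\pi_j:P\to P^j$.

\begin{lem}\label{proj}
There are linear maps $\psi_j:P\to P^j$, equal to the identity on $P^j$, such that on every 2-plane of $P$
\begin{align}
\e J\psi_j+(1-\e)\sum_iJ\pi_i&\le1\quad\mbox{for each }j,\label{one}\\
\e\sum_iJ\psi_i+(1-\e)(1-\kappa)\sum_iJ\pi_i&\le1.\label{many}
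\end{align}
\end{lem}

\nd Consider the symmetric bilinear form
\[A(z,z')=\langle z,z'\rangle-(1-\e)\sum_i\langle z_i,z_i'\rangle.\]
By (\ref{gram}), $0\le A(z,z)\le2\e\|z\|^2$. On each $P^j$, the form $A$ is $\e$ times the scalar product. Define $\psi_jz\in P^j$ by
\[\e\langle\psi_jz,x\rangle=A(z,x)\quad\mbox{for all }x\in P^j.\]
Then $\psi_j$ is the identity on $P^j$. The Cauchy--Schwarz inequality for $A$ gives
\[\e|\psi_jz|^2=A(z,\psi_jz)\le A(z,z)^{1/2}\e^{1/2}|\psi_jz|.\]
Thus $\e|\psi_jz|^2\le A(z,z)$, that is,
\be\label{q1}\e|\psi_jz|^2+(1-\e)\|z\|^2\le|z|^2.\ee
Likewise, for $w=\sum\psi_iz$ we have $\e\|w\|^2=A(z,w)\le A(z,z)^{1/2}(2\e)^{1/2}\|w\|$. By (\ref{eps}) this gives
\[\e\|w\|^2\le2A(z,z)\le A(z,z)+\kappa(1-\e)\|z\|^2,\]
that is,
\be\label{q2}\e\sum_i|\psi_iz|^2+(1-\e)(1-\kappa)\|z\|^2\le|z|^2.\ee
If $u,v$ is an orthonormal basis of a 2-plane, then $JL\le\frac12(|Lu|^2+|Lv|^2)$ for every linear map $L$. Averaging (\ref{q1}) and (\ref{q2}) over $z=u,v$ proves the lemma.\qed

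\subsection{Cancellation on the overlap}

\noindent\textbf{Proof of Theorem \ref{two}.} Let $T_j$ be the chain given by Definition \ref{Fq} for $K^j$. The $\F_q^m$-chain $T=(T_1,\dots,T_m)$ is carried by the union of the cones in $B$, and has mass $\sum\M(T_j)$. Let $R=(R_1,\dots,R_m)$ be a chain in $P$ with $\pa R=\pa T$, and let $(g_1,\dots,g_m)$ be its coefficient function. We must show that $\M(R)\ge\sum\M(T_j)$.

Lemma \ref{comp}, applied to $R_j$ and $\psi_j$, gives
\be\label{first}\M(T_j)\le\int_{\{g_j\ne0\}}J\psi_j.\ee
Now fix $j$ and choose $\lambda_i\in\F_q$ for $i\ne j$. The map $\pi_j$ vanishes on the other subspaces, so Lemma \ref{comp} also applies to $R_j+\sum_{i\ne j}\lambda_iR_i$ and $\pi_j$. We average the resulting inequality over all choices of the $\lambda_i$. For the statement with $m=2$ we average over the nonzero choices only. We obtain
\be\label{second}\M(T_j)\le\int_{\car R}w_j\,J\pi_j,\ee
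where $w_j\in[0,1]$ is the proportion of choices for which $g_j+\sum_{i\ne j}\lambda_ig_i\ne0$. At a point where at least two of the $g_i$ are nonzero, $w_j=1-\kappa$ for every $j$.

Multiply (\ref{first}) by $\e$ and (\ref{second}) by $1-\e$, and sum over $j$:
\[\sum_j\M(T_j)\le\int_{\car R}\Big(\e\sum_{j:\,g_j\ne0}J\psi_j+(1-\e)\sum_jw_jJ\pi_j\Big).\]
The integrand is at most 1. This follows from (\ref{one}) where exactly one $g_j$ is nonzero, and from (\ref{many}) elsewhere. So the right-hand side is at most $\M(R)$.\qed

\section{The union of two 2-planes}

For two planes Theorem \ref{two} gives the condition $\cos\a\le1/3$. To improve it we replace each $\psi_j$ by two retractions.

\medskip

\noindent\textbf{Proof of Theorem \ref{planes}.} Put $c=\sqrt2-1$, so that $1/c=\sqrt2+1$. Choose orthonormal bases $e,e'$ of $P^1$ and $f,f'$ of $P^2$ such that $E=\operatorname{span}(e,f)$ is orthogonal to $E'=\operatorname{span}(e',f')$. Then $\langle e,f\rangle=cu$ and $\langle e',f'\rangle=cu'$, with $|u|,|u'|\le1$. In the coordinates $ae+bf+a'e'+b'f'$, define maps onto $P^1$ and onto $P^2$ by
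\[\begin{array}{lll}
\pi_1=(a,a'),&\psi_1=(a+\sqrt2ub,\ a'),&\psi_1'=(a,\ a'+\sqrt2u'b'),\\
\pi_2=(b,b'),&\psi_2=(b+\sqrt2ua,\ b'),&\psi_2'=(b,\ b'+\sqrt2u'a').
\end{array}\]

Let $T_j$ be the unit disk of $P^j$ modulo 2, and let $\pa R_j=\pa T_j$. Apply Lemma \ref{comp} to $R_j$ with $\psi_j$ and with $\psi_j'$, each with weight $c/\sqrt2$. Apply it also to $R_1+R_2$ with $\pi_j$, with weight $c$. For each $j$ the three weights add up to 1. Since $R_1+R_2$ vanishes on the overlap of $R_1$ and $R_2$, the chain $(T_1,T_2)$ is minimizing provided that
\begin{align}
\tfrac1{\sqrt2}(J\psi_1+J\psi_1')+J\pi_1+J\pi_2&\le1/c,\label{p1}\\
\tfrac1{\sqrt2}(J\psi_1+J\psi_1'+J\psi_2+J\psi_2')&\le1/c.\label{p2}
\end{align}
The analogue of (\ref{p1}) for $\psi_2,\psi_2'$ follows by symmetry.

Each Jacobian has the form $|\ell\wg\ell'(\xi)|$, with linear forms $\ell$ on $E$ and $\ell'$ on $E'$. A sum $\sum\pm\ell\wg\ell'$ is bounded on unit simple 2-vectors by the norm of the bilinear form $\sum\pm\ell(z)\ell'(z')$ on $E\times E'$. To see this, take a singular value decomposition, and use that the Jacobians of the projections onto two orthogonal 2-planes have sum at most 1.

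So it suffices to prove (\ref{p1}) and (\ref{p2}) with each Jacobian replaced by $|\ell(z)||\ell'(z')|$, and with right-hand side $|z||z'|/c$. The left-hand sides are then convex in $u$, while $|z|=(a^2+b^2+2cuab)^{1/2}$ is concave in $u$. Both sides are invariant under $(u,b)\mapsto(-u,-b)$. Hence we may take $u=1$, and likewise $u'=1$. Then $|z|^2/c$ is the quadratic form
\[N=\begin{pmatrix}\sqrt2+1&1\\1&\sqrt2+1\end{pmatrix}.\]
We must check that every choice of signs gives a bilinear form $L$ of norm at most 1 with respect to $N$. This holds in each of the following four cases.

(i) $L$ is symmetric and $N\pm L\ge0$.

(ii) $L$ has Euclidean norm at most $\sqrt2$. Indeed $N\ge\sqrt2\,I$.

(iii) $L=2(ba'-ab')$. Indeed $\det N=2+2\sqrt2>4$.

(iv) $L=(a+b)(a'-b')$ or $L=(\sqrt2a+2b)a'$, up to sign and the exchanges $a\leftrightarrow b$ and $z\leftrightarrow z'$. The squared norm of $\ell(z)\ell'(z')$ is $N^{-1}(\ell)N^{-1}(\ell')$, which equals $2\sqrt2-2$ and $\sqrt2-\frac12$ respectively.

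Up to a global sign, the forms arising from (\ref{p1}) are
\[\begin{pmatrix}\sqrt2+\sigma&1\\1&\sigma'\end{pmatrix}\quad\mbox{and}\quad\begin{pmatrix}\sigma&-1\\1&\sigma'\end{pmatrix},\qquad\sigma,\sigma'=\pm1.\]
The first falls under (i), because $N-L$ is diagonal and nonnegative, and $N+L\ge\left(\begin{smallmatrix}2\sqrt2&2\\2&\sqrt2\end{smallmatrix}\right)\ge0$. The second falls under (ii) if $\sigma=\sigma'$, and under (iv) otherwise.

In (\ref{p2}), the first two terms give $\pm(\sqrt2aa'+ab'+ba')$ or $\pm(ba'-ab')$. The last two give $\pm(\sqrt2bb'+ab'+ba')$ or $\pm(ba'-ab')$. Up to sign, the nonzero sums are $\left(\begin{smallmatrix}\sqrt2&2\\2&\sqrt2\end{smallmatrix}\right)$, which satisfies (i); $\sqrt2(aa'-bb')$, which satisfies (ii); the form in (iii); and the second form in (iv).\qed

\section{Minimal cones of dimension at least 3}

The next lemma is an explicit form of Lawlor's retraction \cite{La91}, for a subspace of any dimension.

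\begin{lem}\label{lawlor}
Let $d\ge3$ and let $P\subset\R^n$ be a subspace. There is an admissible map $\Pi:\R^n\to P$ which is the identity on $P$ and satisfies $|\Pi z|\le|z|$ and $J\Pi\le1$, such that $\Pi z\ne0$ only if the angle from $z$ to $P$ is less than $\theta_d/2$.
\end{lem}

\nd Write $z=x+y$ with $x\in P$ and $y\perp P$. Put $k=\sqrt{d(d-2)}$ and $t=k|y|/|x|$. Set $\Pi z=(\cos t)^{1/d}x$ if $x\ne0$ and $t<\pi/2$, and $\Pi z=0$ otherwise. Only the bound on the Jacobian needs a proof.

Let $h=(\cos t)^{1/d}$ and $\rho=h|x|$. The nonzero singular values of $D\Pi$ are $|\nabla\rho|$ and, in the directions of $P\cap x^\perp$, the number $h\le1$. Thus $J\Pi\le\max\{h^d,h^{d-1}|\nabla\rho|\}$. Differentiating $\rho^d=|x|^d\cos t$, we get
\begin{align*}
d^2h^{2d-2}|\nabla\rho|^2&=(d\cos t+t\sin t)^2+k^2\sin^2t\\
&=d^2-\big(2d(1-t\cot t)-t^2\big)\sin^2t.
\end{align*}
This is at most $d^2$, since $1-t\cot t\ge t^2/3$.\qed

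\noindent\textbf{Proof of Theorem \ref{high}.} Let $\Pi_j$ be the map of Lemma \ref{lawlor} for the span $P^j$ of $K^j$. The sets $\Omega_j=\{\Pi_j\ne0\}$ are pairwise disjoint, by the triangle inequality on the sphere.

Let $K=\bigcup K^j$, let $\varphi$ be a deformation in $B$, and put $F=\varphi(K\cap B)$. The restriction of $\Theta_\delta\circ\Pi_j\circ\varphi$ to $P^j$ is a deformation in $B\cap P^j$. So the minimality of $K^j$ and (\ref{area}) give
\[\H^d(K^j\cap B)\le\int_FJ\Pi_j\le\H^d(F\cap\Omega_j).\]
Summing over $j$, we obtain $\H^d(K\cap B)\le\H^d(F)$.\qed

\section{The optimal angle}

For a Euclidean space $V$ we give $V_\C=V\oplus iV$ its real scalar product. In Subsections 6.1 to 6.4 we take $d\ge8$ and $\a=2\pi/(3d)$.

\subsection{Reduction to equal angles}

\begin{lem}\label{dil}
Let $P^1,P^2$ be subspaces with $\a_{P^1,P^2}\ge\a$. There are a Euclidean space $V$ and a linear isometric embedding of $P^1+P^2$ in $V_\C$ which sends $P^1$ into $P^+=e^{i\a/2}V$ and $P^2$ into $P^-=e^{-i\a/2}V$.
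\end{lem}

\nd The quadratic form $|x|^2+|y|^2+2\langle x,y\rangle/\cos\a$ on $P^1\times P^2$ is nonnegative. Let $V$ be the quotient by its kernel. The natural maps $\iota_j:P^j\to V$ are isometric, and $\langle\iota_1x,\iota_2y\rangle\cos\a=\langle x,y\rangle$. Hence $x+y\mapsto e^{i\a/2}\iota_1x+e^{-i\a/2}\iota_2y$ is an isometric embedding.\qed

\subsection{Four retractions}

Let $z\cdot z$ denote the complex bilinear square of $z\in V_\C$. If $z\cdot z\notin(-\infty,0]$, write its argument as $2\phi$ with $|\phi|<\pi/2$. Then
\[z=e^{i\phi}(x+iy),\qquad x,y\in V,\quad\langle x,y\rangle=0,\quad|y|<|x|,\]
and $\phi,x,y$ are smooth functions of $z$. Put $\omega=x/|x|$, $s=|y|/|x|$ and $\tau=6s^2$. Where $\tau<1$, put
\[h=(1-\tau)^{1/d},\qquad\rho=h|x|,\qquad W=\rho^de^{id\phi}\in\C.\]
For $\vt\in\{\pm\frac\pi6,\pm\frac\pi2\}$ let $\ell_\vt(w)=\frac2{\sqrt3}\operatorname{Re}(e^{-i\vt}w)$. Define $\Phi_\vt:V_\C\to V$ by
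\[\Phi_\vt(z)=\ell_\vt(W)^{1/d}\,\omega\quad\mbox{on }\Omega_\vt=\{\tau<1,\ |d\phi-\vt|<\pi/2\},\]
and $\Phi_\vt=0$ elsewhere.

The map $\Phi_\vt$ is smooth on $\Omega_\vt$. On this set $|\phi|<\pi/d$ and $s^2<1/6$, so every nonzero boundary point of $\Omega_\vt$ lies in the domain of $\phi$, and has $\tau=1$ or $|d\phi-\vt|=\pi/2$. Hence $\Phi_\vt$ is continuous.

On $P^\pm$ we have $s=0$ and $d\phi=\pm\pi/3$. Therefore:
\begin{itemize}
\item $\Phi_{\pi/6}$ and $\Phi_{\pi/2}$ equal the isometry $e^{i\a/2}x\mapsto x$ on $P^+$, and vanish on $P^-$;
\item $\Phi_{-\pi/6}$ and $\Phi_{-\pi/2}$ equal the isometry $e^{-i\a/2}x\mapsto x$ on $P^-$, and vanish on $P^+$;
\item $\Omega_{\pi/2}$ and $\Omega_{-\pi/2}$ are disjoint.
\end{itemize}

\subsection{The estimate for the Jacobians}

\begin{pro}\label{jac}
If $|\vt-\vt'|$ is $\pi/3$ or $2\pi/3$, then $J\Phi_\vt+J\Phi_{\vt'}\le2$ at every point and on every $d$-plane.
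\end{pro}

In particular the four maps are admissible. We need an elementary inequality.

\begin{lem}\label{quad}
Let $Q$ be a quadratic form on $\C=\R^2$ with eigenvalues $1$ and $1/3$. Let $\beta=Q(1)$ and $0\le\mu\le1$. Then for all $t=(t_0,t_1,t_2)\in\R^3$,
\[Q(t_0+it_1)+\beta\big(\mu t_1+\sqrt{1-\mu^2}\,t_2\big)^2\le\big(1+\tfrac32\mu^2\big)|t|^2.\]
\end{lem}

\nd Since $\beta\le1$, the case $\mu=0$ is clear. Let $\mu>0$ and $\lambda=1+\frac32\mu^2$. The form $A=\lambda|t|^2-Q(t_0+it_1)$ is positive definite. The assertion is equivalent to $\beta A^{-1}(\nu)\le1$, where $\nu=(0,\mu,\sqrt{1-\mu^2})$. Using $\mu^2/(\lambda-1)=\frac23$ and $\lambda-\frac13\ge\frac23\lambda$, we find
\[A^{-1}(\nu)=\frac{\mu^2(\lambda-\beta)}{(\lambda-1)(\lambda-\frac13)}+\frac{1-\mu^2}\lambda\le\frac{\lambda-\beta+1}\lambda.\]
Finally, $\lambda-\beta(\lambda-\beta+1)=(1-\beta)(\lambda-\beta)\ge0$.\qed

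\noindent\textbf{Proof of Proposition \ref{jac}.} Fix a point $z\in\Omega_\vt\cup\Omega_{\vt'}$ and a unit simple $d$-vector $\xi$.

\textbf{Step 1. The differentials.} Choose an orthonormal basis $v_1=\omega,v_2,\dots,v_N$ of $V$ with $y=s|x|v_2$. Write a tangent vector at $z$ as $e^{i\phi}(X+iY)$. The components $X_j,Y_j$ are orthonormal coordinates on $V_\C$.

Differentiating $x+iy=e^{-i\phi}z$ gives $\dot x=X+\dot\phi y$ and $\dot y=Y-\dot\phi x$. The relation $\langle x,y\rangle=0$ then gives $|x|\dot\phi=(sX_2+Y_1)/(1-s^2)$. Also $\rho^d=|x|^d-6|x|^{d-2}|y|^2$.

Consider the linear forms $e=D\rho$, $f=\rho\,D\phi$, and $\eta_j=\rho\,\langle D\omega,v_j\rangle$ for $j\ge2$. Write $g=\eta_2$. The formulas above yield
\begin{gather*}
h^{d-1}e=\Big(1-\frac{d-2}d\tau\Big)X_1-\frac{12s}dY_2,\\
f=h\,\frac{sX_2+Y_1}{1-s^2},\qquad g=h\,\frac{X_2+sY_1}{1-s^2},\qquad\eta_j=hX_j\quad(j\ge3).
\end{gather*}
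Thus $e$ is orthogonal to $f$ and $g$. The cosine of the angle between $f$ and $g$ is $\mu=2s/(1+s^2)$. We have
\be\label{fg}\tfrac32\mu^2\le\tau,\qquad|f|^2=|g|^2=h^2\frac{1+s^2}{(1-s^2)^2}\le h^2(1+\tau).\ee
The last inequality holds because $(1+6r)(1-r)^2-(1+r)=r(1-3r)(3-2r)$ is nonnegative for $r=s^2<1/6$.

Put $\Lambda=\max\{|e|^2,|f|^2\}$. We claim that
\be\label{key}h^{2d-2}\Lambda\,(1+\tau)\le1.\ee
For $f$, (\ref{fg}) gives $h^{2d-2}|f|^2(1+\tau)\le(1-\tau)^2(1+\tau)^2\le1$. For $e$ we use $d\ge8$:
\[h^{2d-2}|e|^2=\Big(1-\frac{d-2}d\tau\Big)^2+\frac{24\tau}{d^2}\le\Big(1-\frac34\tau\Big)^2+\frac38\tau.\]
The product of the right-hand side with $1+\tau$ is $1-\frac18\tau-\frac9{16}\tau^2(1-\tau)\le1$. This proves (\ref{key}).

\textbf{Step 2. The Jacobians.} Let $\zeta=e^{id\phi}$, so that $DW=d\rho^{d-1}\zeta(e+if)$. Put $U=\ell_\vt(W)=\rho^d\ell_\vt(\zeta)$. If $z\in\Omega_\vt$, the components of $D\Phi_\vt$ in the basis $(v_j)$ are
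\[U^{1/d-1}\rho^{d-1}\ell_\vt(\zeta(e+if))\quad\mbox{and}\quad U^{1/d}\rho^{-1}\eta_j\quad(j\ge2).\]
For $I\subset\{2,\dots,N\}$ let $\eta_I$ be the exterior product of the $\eta_j$, $j\in I$. The Cauchy--Binet formula gives
\[(J\Phi_\vt)^2=\sum_{|I|=d-1}\ell_\vt\big(\zeta\,[(e+if)\wg\eta_I](\xi)\big)^2+\ell_\vt(\zeta)^2\sum_{|I|=d}\eta_I(\xi)^2.\]
If $z\notin\Omega_\vt$, the left-hand side is $0$, so it is still bounded by the right-hand side.

Let $Q(w)=\frac12\big(\ell_\vt(\zeta w)^2+\ell_{\vt'}(\zeta w)^2\big)$ and $\beta=Q(1)$. The eigenvalues of $Q$ are $\frac23(1\pm\cos(\vt-\vt'))$, that is, $1$ and $1/3$. We obtain
\[\Big(\frac{J\Phi_\vt+J\Phi_{\vt'}}2\Big)^2\le\Sigma:=\sum_{|I|=d-1}Q\big([(e+if)\wg\eta_I](\xi)\big)+\beta\sum_{|I|=d}\eta_I(\xi)^2.\]

\textbf{Step 3. The bound $\Sigma\le1$.} Let $E$ be the 4-dimensional space with coordinates $X_1,X_2,Y_1,Y_2$. For $S\subset\{3,\dots,N\}$, let $\xi_S\in\wg_{d-|S|}E$ be the coefficient in $\xi$ of the product of the directions $X_j$, $j\in S$. Then $\sum_S|\xi_S|^2\le1$. Group the terms of $\Sigma$ according to $S=I\bs\{2\}$. It suffices to show that each $S$ contributes at most $|\xi_S|^2$. There are three cases.

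If $|S|=d$, the contribution is $\beta h^{2d}|\xi_S|^2\le|\xi_S|^2$.

If $|S|=d-1$, then $\xi_S$ is a vector, and the contribution is
\[h^{2d-2}\big[Q(e(\xi_S)+if(\xi_S))+\beta g(\xi_S)^2\big].\]
Write $g=\mu f+\sqrt{1-\mu^2}\,f'$, where $f'$ is orthogonal to $e,f$ and $|f'|=|f|$. Apply Lemma \ref{quad} to $t=(e(\xi_S),f(\xi_S),f'(\xi_S))$, for which $|t|^2\le\Lambda|\xi_S|^2$. By (\ref{fg}), the contribution is at most $h^{2d-2}\Lambda(1+\tau)|\xi_S|^2$.

If $|S|=d-2$, the contribution is
\[h^{2d-4}Q\big((e\wg g)(\xi_S)+i(f\wg g)(\xi_S)\big).\]
The forms $e\wg g$ and $f\wg g$ are orthogonal, and their squared norms are at most $\Lambda|g|^2$. Since $Q(w)\le|w|^2$, (\ref{fg}) again gives the bound $h^{2d-2}\Lambda(1+\tau)|\xi_S|^2$.

In the last two cases we conclude by (\ref{key}).\qed

\subsection{Minimality of the union}

\noindent\textbf{Proof of Theorem \ref{sharp} $1^\circ$.} By Lemma \ref{dil} we may assume that $K^1\subset P^+$ and $K^2\subset P^-$. Let $T_1,T_2$ be the corresponding chains modulo 2. Let $R=(R_1,R_2)$ be an $\F_2^2$-chain in $V_\C$ with $\pa R_j=\pa T_j$, and put $R_3=R_1+R_2$. Lemma \ref{comp} gives
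\begin{align*}
2\M(T_1)&\le\int_{\car R_1}J\Phi_{\pi/6}+\int_{\car R_3}J\Phi_{\pi/2},\\
2\M(T_2)&\le\int_{\car R_2}J\Phi_{-\pi/6}+\int_{\car R_3}J\Phi_{-\pi/2}.
\end{align*}
Almost every point of $\car R$ lies in exactly two of the three carriers. Moreover, $J\Phi_{\pi/2}$ and $J\Phi_{-\pi/2}$ are never both nonzero. So when we add the two inequalities, the total integrand is at each point at most $J\Phi_\vt+J\Phi_{\vt'}$, where $\{\vt,\vt'\}$ is one of the pairs
\[\{\tfrac\pi6,-\tfrac\pi6\},\qquad\{\tfrac\pi6,\pm\tfrac\pi2\},\qquad\{-\tfrac\pi6,\pm\tfrac\pi2\}.\]
Proposition \ref{jac} applies to all of them. Hence $\M(T_1)+\M(T_2)\le\M(R)$, and $(T_1,T_2)$ is minimizing.\qed

\subsection{Smaller angles}

\noindent\textbf{Proof of Theorem \ref{sharp} $2^\circ$.} Now let $d\ge2$ and $0<\a<2\pi/(3d)$. Let $K\subset V$ be a minimal cone. The two copies $e^{\pm i\a/2}K\subset V_\C$ are at angle $\a$.

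Put $w_\pm=e^{\pm id\a/2}$. For small $t>0$, the tripod $[0,t]\cup[t,w_+]\cup[t,w_-]$ has length
\[L=2+t\big(1-2\cos(d\a/2)\big)+O(t^2)<2.\]
Let $\gamma_\pm:[0,1]\to\C$ be a Lipschitz parametrization of the principal $d$-th root of the path $[0,t]\cup[t,w_\pm]$, running from $0$ to $e^{\pm i\a/2}$. For $r\ge1$ put $\gamma_\pm(r)=re^{\pm i\a/2}$.

Consider the map $re^{\pm i\a/2}\omega\mapsto\gamma_\pm(r)\omega$, where $\omega$ is a unit vector of $V$. It is Lipschitz on the union of the two subspaces $e^{\pm i\a/2}V$, and it is the identity outside $B$. So it extends to a deformation in a larger ball. The images of the two cones share the part corresponding to $[0,t]$. By the area formula, the image of their union in $B$ has measure at most
\[\H^{d-1}(K\cap\pa B)\int_{\gamma_+\cup\gamma_-}|\gamma|^{d-1}\,d\H^1(\gamma)=\frac Ld\,\H^{d-1}(K\cap\pa B)=L\,\H^d(K\cap B).\]
This is less than $2\H^d(K\cap B)$, so the union is not minimal.\qed

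Two $d$-planes with all characteristic angles equal to $\a$ are congruent to the pair $e^{\pm i\a/2}\R^d$. So Corollary \ref{morgan} follows from the two parts of Theorem \ref{sharp}.

\section{Perspectives}

The natural common extension of our results would say that two arbitrary Almgren minimal cones of dimension $d\ge2$ have a minimal union as soon as their angle is at least $2\pi/(3d)$. We have proved this for $d\ge8$ and $\F_2$-minimal cones, and with $\theta_d$ in place of $2\pi/(3d)$ for $d\ge3$ and all minimal cones. Three questions remain.

$1^\circ$ Is the almost orthogonal union of two arbitrary 2-dimensional Almgren minimal cones minimal? The retraction of Lemma \ref{lawlor} degenerates for $d=2$, where $k=0$. The cancellation of Section 3 has no evident counterpart for deformations.

$2^\circ$ Does Theorem \ref{sharp} $1^\circ$ hold for $2\le d\le7$? The assumption $d\ge8$ was needed for (\ref{key}). For 2-planes, the equal angles left undecided are those in $[\pi/3,\arccos(\sqrt2-1))$.

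$3^\circ$ All our criteria involve only the smallest characteristic angle. Morgan's conjecture for unequal angles remains open when the smallest one is below our thresholds.

\end{document}
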